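\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Special Lagrangians for knots]{Special Lagrangian branes for all knots \\ in the Stenzel metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conormal bundle of a knot $K\subset S^3$ is special Lagrangian for the Ricci-flat Stenzel metric on $T^*S^3$ only if $K$ is a great circle. We show that every knot type is nevertheless carried by a special Lagrangian. For each $K$ we construct a complete, properly embedded, exact special Lagrangian solid torus whose ideal boundary is Legendrian isotopic to the conormal torus of $K$. It is built from a grid diagram of $K$, by placing a special Lagrangian $\R^3$ at each vertex and opening a neck along a half-line for each edge.
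\end{abstract}

\maketitle

\section{Introduction}

Complete calibrated submanifolds~\cite{HL} of curved manifolds with special holonomy are hard to find, and most known examples have a large symmetry group or a bundle structure. Karigiannis and Min-Oo~\cite{KM} proved that the conormal bundle of a submanifold of $S^n$ is special Lagrangian for the Stenzel metric~\cite{St} exactly when the submanifold is austere. Cohomogeneity one examples are given in~\cite{An,IM}.

The conormal bundles of most interest in physics are those of knots in $S^3$. Ooguri and Vafa~\cite{OV} placed a brane on the conormal bundle of a knot $K$ in order to recover the HOMFLYPT invariants of $K$ from topological strings. These Lagrangians and their relatives have been studied intensively~\cite{Ta,Ko,DSV,AENV}. A supersymmetric brane should be \emph{special} Lagrangian. However, an austere curve is a geodesic, so by~\cite{KM} the conormal bundle is special only for a great circle. One is led to ask which knot types can be represented by any special Lagrangian at all. To our knowledge no example was known for a non-trivial knot.

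We prove in Theorem~\ref{main} that \emph{all} knot types can be. The geometric idea is as follows. Every knot is isotopic to a polygon whose vertices lie alternately on two orthogonal great circles. To each vertex we attach an $\mathrm{SO}(3)$-invariant special Lagrangian $\R^3$. Two of these, one from each circle, are asymptotic to each other along a ray, because their centres are at distance exactly $\pi/2$. We are free to open a thin neck along any such ray, and we do so for the edges of the polygon. The necks begin at a finite radius and run out to infinity.

In Section~\ref{review} we recall the Stenzel metric, state the theorem, and describe the building blocks. Section~\ref{necks} treats the local model for the beginning of a neck. In Section~\ref{approx} we construct a family of approximate solutions, and in Section~\ref{linear} we invert the linearized equation modulo an explicit cokernel. The main difficulty is that the necks have codimension two, so they interact logarithmically and at all scales. In Section~\ref{proof} we choose the parameters so as to remove the cokernel, prove embeddedness, and identify the knot.

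{\em Remark.} The building blocks are not new. The invariant copies of $\R^3$ appear in~\cite{An,IM}, the cross-section of a neck is a two-dimensional Lawlor neck~\cite{La}, and the model of Section~\ref{necks} is one of Joyce's evolving paraboloids~\cite{J}. Cancelling a cokernel by geometric parameters is the method of Kapouleas~\cite{Ka}. For other work on special Lagrangians with cylindrical tangent cones see~\cite{CL,Ye}.

\section{Review of the Stenzel metric} \label{review}

Let $U$ be the unit cotangent bundle of $S^3$, the set of orthonormal pairs $(q,\nu)$ in $\R^4$. Its contact form is $\alpha=\nu\cdot dq$, and the Reeb flow $g_a$ is the geodesic flow. We write covectors as $P\nu$ with $P\ge0$, so the Liouville form is $P\alpha$.

For $\ep>0$ we identify $T^*S^3$ with the quadric $\{\sum z_j^2=\ep\}\subset\C^4$ by
\[
z=\sqrt\ep\,(q\cosh w-i\nu\sinh w),\qquad P^3=\mathrm{const}\cdot\ep^2(\sinh4w-4w).
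\]
Then $\omega=d(P\alpha)$ is Stenzel's Ricci-flat K\"ahler form~\cite{St}. We normalize the holomorphic volume form $\Omega$ so that $\operatorname{Re}\Omega$ calibrates the zero section. A Lagrangian has a phase $\Theta\in\R/\pi\mathbb Z$, and we call it special if $\Theta=0$. We fix signs so that the Hamiltonian deformation by a function $h$ changes $\Theta$ by $\Delta h$ to first order.

Different values of $\ep$ give homothetic structures, so we may take $\ep$ as small as we like. As $\ep\to0$ the structure converges to the conifold, a Calabi--Yau cone on which $g_a$ acts isometrically. Its radius $r$ satisfies $P=\mathrm{const}\cdot r^2$. On $r\ge\ep^{1/3}$ the two structures differ by $O(\ep r^{-3})$, with all scale invariant derivatives.

\begin{defn}
Let $L\subset T^*S^3$ be a properly embedded exact Lagrangian, with $P\alpha|_L=df$. If $L$ is transverse to $\{P=c\}$, then
\[
\{\,g_{-f/c}(q,\nu):(q,c\nu)\in L\,\}
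\]
is an immersed Legendrian in $U$, which we call a \emph{slice} of $L$. If the slices are defined and embedded for all large $c$, their Legendrian isotopy class is the \emph{ideal boundary} of $L$.
\end{defn}

Every slice of the conormal bundle of $K$ is the conormal torus $\Lambda_K$.

\begin{thm}\label{main}
Let $K\subset S^3$ be any knot. There is a complete, properly embedded, exact special Lagrangian $L$ in $T^*S^3$ with the Stenzel metric, calibrated by the same form as the zero section, such that:
\begin{enumerate}
\item $L$ is diffeomorphic to $S^1\times\R^2$;
\item the ideal boundary of $L$ is $\Lambda_K$;
\item the meridian of $\Lambda_K$ bounds a disc in $L$.
\end{enumerate}
If $K$ has a grid diagram of size $N$, then $L$ can be chosen so that its tangent cone at infinity is a union of $2N$ cones over Legendrian spheres.
\end{thm}

\begin{rmk}
By Shende's theorem~\cite{Sh}, the Legendrian isotopy class of $\Lambda_K$ determines $K$ up to mirror image. So the knot can be recovered from $L$.
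\end{rmk}

\subsection*{Special Lagrangian planes}
Define $\psi=\psi(P)\in[0,\pi/4)$ by $\cos2\psi=2w/\sinh2w$. For $c\in S^3$, let $\Pi_c^\pm$ be obtained by moving each covector $P\nu\in T_c^*S^3$ for time $\pm\psi(P)$ along the geodesic flow. Since $\psi$ is a smooth odd function of $P$, this is a Hamiltonian image of the fibre.

The points of $\Pi_c^\pm$ are $\sqrt\ep(c\cos\zeta+\nu\sin\zeta)$ with $\zeta=\pm\psi-iw$. On them $\Omega$ is a real multiple of $\sin^2\zeta\,d\zeta\wedge\mathrm{vol}_{S^2}$. The definition of $\psi$ says that $\operatorname{Im}(2\zeta-\sin2\zeta)=0$, so $\Pi^\pm_c$ is special Lagrangian. It is asymptotic to the cone over the sphere $g_{\pm\pi/4}(U_c)$.

Distinct planes of the same sign are disjoint. If $c\perp c'$, then $\Pi_c^+$ and $\Pi_{c'}^-$ are disjoint because $2\psi<\pi/2$, but their cones share exactly one ray. Put
\[
\Phi_0(r)=\int_1^r(\tfrac\pi4-\psi)\,dP,\qquad \delta=\Phi_0'(1).
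\]
We write $\lesssim$ and $\approx$ for bounds uniform in $\ep$ and in the parameters introduced below. The formula for $\psi$ gives
\begin{equation}\label{Phi0}
\Phi_0'\approx\ep r^{-2}\log(2+r^3/\ep)\quad(r\ge\ep^{1/3}),\qquad \Phi_0/\delta\to1-1/r\ \text{ in }C^\infty_{\rm loc}.
\end{equation}
It also gives $|r^j\partial_r^j\Phi_0|\lesssim\delta r^{-1/2}$ for $r\ge1$, $j\ge1$, and $\Phi_0\approx\delta$ for $r\ge2$.

\begin{lemma}\label{chart}
Let $c\perp c'$. Near the lift to $U$ of the great circle $c\cos a+c'\sin a$ there are coordinates $(a,X,Y)\in S^1\times\R^2\times\R^2$ in which
\[
\alpha=da+\tfrac12(Y\cdot dX-X\cdot dY),
\]
and in which the unit sphere over $c\cos s+c'\sin s$ is
\[
\{a=s,\ (X,Y)=(Z\cos s,Z\sin s),\ Z\in\R^2\}.
\]
Put $x=\sqrt PX$, $y=\sqrt PY$ and $t=(a-\pi/4)\,dP/dr$. Then $\omega=dr\wedge dt+dy\wedge dx$. At points of the ray $t=x=y=0$, the cone structure agrees, up to the sign of $\Omega$, with the flat structure of the complex coordinates $(r+it,\,y+ix)$.
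\end{lemma}

\begin{proof}
To first order the coordinates are defined by $q+i\nu=e^{-ia}(c+ic'+iX-Y)$, with $X,Y\perp c,c'$. Consider the compact group acting on the space of oriented great circles that is generated by three kinds of maps:
\begin{itemize}
\item rotations of the $(c,c')$-plane, which rotate $X$ into $Y$;
\item the group $\mathrm O(2)$ of the orthogonal plane;
\item the reflection $c'\mapsto-c'$ combined with reversal of orientation.
\end{itemize}
The last is anti-symplectic and sends $(X,Y)$ to $(X,-Y)$. Its fixed set near the origin consists of the circles through $c$. The equivariant Darboux theorem gives coordinates $(X,Y)$ in which the action is linear. We then choose $a$ to put $\alpha$ in the stated form. This gives the sphere over $c$, and the others follow by rotation.

At a point of the ray, the cone metric is compatible with $\omega$. It is invariant under $\mathrm O(2)$, and under a rotation composed with the reverse geodesic flow. Hence it is the flat metric. The phase of $\Omega$ is fixed by the fact that $\{t=y=0\}$, the cone of $\Pi_c^+$, is special.
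\end{proof}

We call $\{t=-H_r,\ y=H_x\}$ the \emph{$+$graph} of a potential $H(r,x)$, and $\{t=H_r,\ x=H_y\}$ the \emph{$-$graph} of $H(r,y)$. Thus $\Pi_c^+$ and $\Pi_{c'}^-$ are the $\pm$graphs of $\Phi_0$. Adding $G$ to the potential of a $\pm$graph is the Hamiltonian deformation by $\pm G$.

\section{A local model for the necks} \label{necks}

A function $\Psi(r,\tau)$ defines, on the set where $\Psi_\tau\ge0$, the Lagrangian
\begin{equation}\label{NPsi}
x=e^\tau\xi,\qquad y=e^{-\tau}\xi,\qquad t=-\Psi_r,\qquad \xi=\sqrt{\Psi_\tau}\,(\cos\phi,\sin\phi).
\end{equation}
It is smooth at $\xi=0$ if $\Psi_{r\tau}\ne0$, with coordinates $(\tau,\xi)$. Up to sign, the flat holomorphic volume form pulls back to
\[
d(r-i\Psi_r)\wedge d(-\Psi_\tau\sinh2\tau+i\Psi_\tau)\wedge d\phi .
\]
Its imaginary and real parts are $dr\wedge d\tau\wedge d\phi$ times, respectively,
\begin{equation}\label{imre}
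\Psi_{\tau\tau}-\Psi_{r\tau}^2\sinh2\tau+\Psi_{rr}(\Psi_\tau\sinh2\tau)_\tau,\qquad
\Psi_{rr}\Psi_{\tau\tau}-\Psi_{r\tau}^2-(\Psi_\tau\sinh2\tau)_\tau .
\end{equation}

We shall use $\Psi=s(r)\tau+\frac14\beta(r)\sinh2\tau$ with $\beta\ge0$. The part $\tau\ge1$ is the $+$graph of the critical value in $\tau$ of $\Psi+\frac12|x|^2e^{-2\tau}$. This value is
\begin{equation}\label{Hstar}
H_*=\frac s2\log\frac{2(R-s)}\beta+\frac R2,\qquad R=\sqrt{s^2+\beta\big(|x|^2-\tfrac14\beta\big)} .
\end{equation}
When $\beta=0$ and $s>0$ this means $H_*=s\log(|x|/\sqrt s)+s/2$. The part $\tau\le-1$ is the $-$graph of the same function of $|y|$.

Taking $s=r$ and $\beta=1$ makes the first expression in~\eqref{imre} vanish. We obtain a special Lagrangian $M\cong\R^3$ in $\C^3$:
\[
x=e^\tau\xi,\qquad y=e^{-\tau}\xi,\qquad t=-\tau,\qquad r=|\xi|^2-\tfrac12\cosh2\tau .
\]
Its blow-down is the union of the planes $\{t=y=0\}$ and $\{t=x=0\}$. The two sheets are joined by a neck along $r>0$, and pass each other at distance $2|\tau|$ along $r<0$. We call the region near the origin the \emph{tip}.

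On functions independent of $\phi$, the Laplacian of $M$ is a multiple of $\partial_\tau^2+\frac12\cosh2\tau\,\Delta_\xi$. Therefore the space
\[
\mathcal K=\operatorname{span}\{1,\ \tau,\ r,\ x_1,\ x_2,\ y_1,\ y_2,\ r\tau+\tfrac12\sinh2\tau\}
\]
consists of harmonic functions.

\begin{lemma}\label{liouville}
A harmonic function on $M$ with polynomial growth of order less than $3/2$ lies in $\mathcal K$.
\end{lemma}

\begin{proof}
Put $e(R)^2=\inf_{k\in\mathcal K}R^{-3}\int_{M\cap B_R}|h-k|^2$. We claim that there is $\vartheta\in(0,1)$ such that $e(\vartheta R)\le\vartheta^{3/2}e(R)$ for all large $R$ and all harmonic $h$. The lemma follows by iteration.

Suppose the claim fails along $R\to\infty$. Subtract the best $k$, normalize $e(R)=1$, and rescale by $1/R$. By the mean value inequality on minimal submanifolds~\cite{MS}, the functions are bounded on the ball of radius $1/2$. They subconverge there in $L^2$ to bounded harmonic functions on the two planes minus the axis, and these extend harmonically.

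On the two planes, $\tau/\log R\to\pm\frac12$ and $(r\tau+\frac12\sinh2\tau)/(R\log R)\to\pm\frac r2$. So every pair of affine functions is a limit of elements of $\mathcal K$. Taylor's theorem gives $\limsup e(\vartheta R)\le C\vartheta^2$, a contradiction for small $\vartheta$.
\end{proof}

\section{Approximate solutions associated to a knot} \label{approx}

Every knot has a grid diagram~\cite{Cr}. In the join $S^3=S^1*S^1$ this means the following (see~\cite{DP}). The knot is isotopic to a geodesic polygon $K$ with $N\ge2$ \emph{positive} vertices on a great circle and $N$ \emph{negative} vertices on the orthogonal great circle, each edge joining a positive vertex to a negative one.

Let $\Pi_i=\Pi_{c_i}^\pm$ be the plane at the vertex $c_i$, with the sign of that vertex. Their cones meet along $N^2$ rays, of which $2N$ correspond to edges $e=(i,j)$. We always take $i$ positive and $j$ negative.

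Fix a small $\eta>0$ such that the tubes $|a-\pi/4|,|X|,|Y|\le3\eta$ about these rays are disjoint. We also require $|\mathbf t_1+\mathbf t_2|<2-2\eta^2$ for the two unit vectors along the edges leaving any vertex. Fix $\kappa\in(0,1/4)$ smaller than the least positive degree of a homogeneous harmonic function on the cone of $\Pi_i$. Let $\gamma$ be $2\pi$ divided by the area of the link of that cone.

\subsection{The parameters}
Two large constants $A$ and $B$ will be chosen in this order, and then $\ep$ will be taken small. The symbol $o(1)$ refers to $\ep\to0$ with $A,B$ fixed. Put $r_k=4e^{(k-1)A}$, and call $[r_k,r_{k+1}]$ the $k$th \emph{block}. The parameters are
\[
\theta_{i,k}\in[\tfrac12,2]\quad\text{for each vertex and block},\qquad v_e\in[-B,B]^7\quad\text{for each edge}.
\]
Let $\theta_i(r)$ vanish for $r\le r_1$ and equal $\theta_{i,k}$ on the $k$th block. On the first unit of $\log r$ in each block we interpolate from the previous value by a fixed smooth cutoff.

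Define functions $f_i(r)$, vanishing for $r\le r_1$, by the system
\begin{equation}\label{ode}
rf_i'=\gamma\,\theta_i(r)\sum_{e\ni i}\frac{\Phi_e}T,\qquad \Phi_i=\Phi_0+f_i,\qquad \Phi_e=\tfrac12(\Phi_i+\Phi_j).
\end{equation}
Here, for $r\ge1/4$,
\[
\bar\Phi=\delta+\sum_if_i,\qquad T_0=\log\big(r/\sqrt{\bar\Phi}\big),\qquad T=T_0+\tfrac12\log T_0 .
\]
Put $\sigma=\bar\Phi/T$ and $\lambda=\sigma(1)$. Then $\lambda\approx\ep$ and $\log(r/\sqrt\sigma)=T+O(1)$.

\begin{lemma}\label{slow}
The solution exists for all $r$, with $rT'=1+o(1)$ and $r\sigma'/\sigma=O(1/T)$. For $r\ge2$ and $j\ge1$,
\[
\Phi_e\approx\bar\Phi,\qquad |r^j\partial_r^jf_i|\lesssim\sigma,\qquad |r^j\partial_r^j(\Phi_e/T)|\lesssim\sigma(r^{-1/2}+T^{-1}).
\]
\end{lemma}

\begin{proof}
We have $0\le r\bar\Phi'\lesssim\bar\Phi/T$. This gives everything except the lower bound for $\Phi_e$. It also shows that $\bar\Phi$ grows by a bounded factor while $T$ doubles. So $\Phi_e\gtrsim\delta\gtrsim\bar\Phi$ as long as $T\le2T(r_2)$.

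For $r\ge r_2$ we have $T\,d\Phi_e/dT\gtrsim\Phi_{e'}$ whenever $e$ and $e'$ share a vertex. At any time $T_*$ some edge has $\Phi_e\gtrsim\bar\Phi$. Divide $[T_*,2T_*]$ into $2N$ equal parts and move along the polygon one edge at a time. We find that $\Phi_e\gtrsim\bar\Phi$ for all edges at time $2T_*$.
\end{proof}

\subsection{The Lagrangian $L^0$}
Fix cutoff functions as follows.
\begin{itemize}
\item $\chi(r)$ is supported in $[\frac12,2]$ and equals $1$ near $r=1$.
\item $\chi_0(r)$ vanishes for $r\le\frac14$ and equals $1$ for $r\ge\frac12$.
\item $\zeta$ equals $1$ on $[0,\eta]$ and vanishes beyond $2\eta$.
\end{itemize}
For an edge $e$ write $v_e=(v_1,v_2,v_3,v',v'')$ with $v',v''\in\R^2$, and put
\[
s=s_e=\frac{\Phi_e+\lambda\chi(r)\big(v_1+v_2(r-1)\big)}T .
\]
By~\eqref{Phi0}, $s/\lambda\to1-1/r$ in $C^\infty_{\rm loc}$. So $s$ has a unique zero $r_e=1+o(1)$, and $b=s'(r_e)\approx\lambda$. Let $\beta(r)$ be $b^2$ times a cutoff equal to $1$ for $r\le2$ and $0$ for $r\ge3$.

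In the tube of $e$ take the Lagrangian~\eqref{NPsi} with
\[
\Psi=s\tau+\tfrac14\beta\sinh2\tau+\tfrac12(\Phi_i-\Phi_j).
\]
Its part $\tau\ge1$ is the $+$graph of
\[
\Phi_i+J+\lambda\chi\big(v_1+v_2(r-1)\big),\qquad J=H_*-sT .
\]
We multiply the terms after $\Phi_i$ by $\chi_0(r)\zeta(|X|)$, and do the same on the side $\tau\le-1$. The result then continues outside the tubes as the fibre at $c_i$, moved for time $\pm(\pi/4-d\Phi_i/dP)$ along the geodesic flow. For $r\le1/4$ this is exactly $\Pi_i$.

Finally we apply the time one flow of the Hamiltonians
\[
\mathfrak h_e=\lambda\,\chi(r)\,\zeta(|(X,Y)|)\,\zeta(|a-\tfrac\pi4|)\,\big(v_3(r-1)+v'\cdot x+v''\cdot y\big),
\]
carrying the coordinates $r,\tau,\phi$ along as labels. Call the result $L^0$. Cutting it along the sets $\tau=0$ divides it into \emph{sheets}, one for each vertex.

The Lagrangian $L^0$ is exact. Indeed, before the last flow, on a $\pm$graph of $H$ the Liouville form has the primitive
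\begin{equation}\label{prim}
P(a-\tfrac\pi4)\pm\big(H-\tfrac12x\cdot y\big).
\end{equation}
These primitives agree across the necks, and outside the tubes they are functions of $r$ on each sheet.

\subsection{Scales and norms}
In the tube of an edge, for $r\ge1/4$, put
\[
d=\min\big(r,\ (r_e-r)_++|x|+|y|+\sqrt\beta\big),\qquad \ell=\min\big(r,\ |r-r_e|+d\big).
\]
Elsewhere put $d=\ell=\hat r:=\max(r,\ep^{1/3})$. For $r\ge1/4$ let $\rho^2=\sigma\ell/r$, and for $r<1/4$ let $\rho^2=\lambda$.

Thus $\ell$ is the distance to the tip, $\rho$ is the radius of the neck at that distance, and $d$ is the local curvature scale. In the tubes~\eqref{NPsi} gives $d\approx\rho e^{|\tau|}$.

\begin{lemma}\label{geom}
At each point, $L^0$ rescaled by $1/d$ has uniformly bounded geometry. Where $d\ll\ell$, its metric is
\begin{equation}\label{thinmetric}
dr^2+D\,(d\tau^2+d\phi^2),\qquad D=2s(r)\cosh2\tau\approx d^2,
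\end{equation}
up to a relative error $O(d/\ell)$, with derivatives at scale $d$. As $\ep\to0$, the rescalings subconverge to one of the following.
\begin{enumerate}
\item[(a)] If $r\to0$: a homothetic copy of $\Pi_i$, or its cone.
\item[(b)] If $\ell\lesssim\lambda$: a homothetic copy of $M$.
\item[(c)] If $\lambda\ll\ell\ll r$ and $d\approx\ell$: a flat $\R^3$ minus a half-line.
\item[(d)] If $d\approx r\gtrsim1$: the cone of $\Pi_i$ minus two rays or half-lines.
\item[(e)] If $d\ll\ell$ and $\tau$ is bounded: $\R$ times a Lawlor neck $\{x=e^{2\tau}y,\ x\cdot y=\mathrm{const}\}$.
\item[(f)] If $d\ll\ell$ and $|\tau|\to\infty$: $\R\times(\R^2\setminus0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $d\ll\ell$ we have
\[
s\approx\rho^2,\qquad \Psi_\tau=s\big(1+O(d^2/\ell^2)\big),\qquad |s'|\lesssim\rho^2/\ell,\qquad |\Psi_{rr}|\lesssim\sigma T/r^2\lesssim d/\ell .
\]
By Lemma~\ref{chart} the ambient metric is flat up to $O(d/r+\sigma T/r^2)$. Differentiating~\eqref{NPsi} gives~\eqref{thinmetric}, and hence (e) and (f).

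Case (b) follows from $s=b(r-r_e)+O(\lambda|r-r_e|^2)$. In cases (c) and (d), formula~\eqref{Hstar} shows that $L^0$ is a graph over $\Pi_i$ whose potential has Hessian $O((1+B)\rho^2/d^2)=o(1)$, with similar bounds for the higher derivatives. Case (a) is clear. These cases are exhaustive, so the geometry is bounded.
\end{proof}

Let $T_d=1+\log_+(d/\rho)$ and $T_\ell=1+\log_+(\ell/\rho)$. For $r\ge1/4$ define the weights
\[
W=\Big(\frac\ell r\Big)^\kappa\Big(\frac{T_d}{T_\ell}\Big)^{1/2},\qquad
V=\Big(\frac\ell r\Big)^\kappa\Big[\Big(\frac d\ell\Big)^\kappa+T_\ell^{-1/2}\Big(\frac\rho d\Big)^\kappa\Big].
\]
For $r<1/4$ put $W=V=\hat r^\kappa$. Note that $V\lesssim W$. Let $|\cdot|_{C^{j,1/2}}$ be the H\"older norm on a ball of radius comparable to $d$, rescaled to unit size, and set
\[
\|h\|=\sup\frac{|dh|_{C^{1,1/2}}}{\rho^2W},\qquad \|E\|_*=\sup\frac{d^2\,|E|_{C^{0,1/2}}}{\rho^2V}.
\]
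In particular $|\nabla h|\le\|h\|\rho^2W/d$. We shall use the estimate
\begin{equation}\label{small}
\sup\frac{\rho^2W^2}{d^2V}=o(1).
\end{equation}
For $r\ge1/4$ the quotient is $\lesssim(\ell/r)^\kappa T_\ell^{-1/2}$, and either $\ell/r\le\lambda^{1/2}$ or $T_\ell\gtrsim|\log\ep|$. For $r<1/4$ it is $\lambda\hat r^{\kappa-2}\lesssim\ep^{1/3}$.

\subsection{The error}
A function on $\Pi_i$ can be \emph{transplanted} to the $i$th sheet. We pull it back by the graph projection and, in the necks, multiply by a cutoff that vanishes for $|\tau|\le1$ and equals $1$ for $|\tau|\ge2$.

For an edge $e=(i,j)$, consider the seven pairs of functions on $(\Pi_i,\Pi_j)$ given by
\begin{equation}\label{pairs}
(1,-1),\quad(r-1,1-r),\quad(r-1,r-1),\quad(x_1,0),\quad(x_2,0),\quad(0,y_1),\quad(0,y_2).
\end{equation}
Let $k_e$ be the $\R^7$-valued function obtained by multiplying these by $\lambda\chi\zeta$. Let $\psi_e$ be the transplant of $\Delta_\Pi k_e$.

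\begin{prop}\label{error}
The phase of $L^0$ is $E=E^\flat+\sum_ev_e\cdot\psi_e$, where $\|E^\flat\|_*\le C$ for small $\ep$, with $C$ independent of $A$ and $B$. The same bound holds for higher derivatives at scale $d$.
\end{prop}

\begin{proof}
We have $E=0$ for $r\le1/4$. Elsewhere rescale so that $r\approx1$, so that $\sigma^2\lesssim\rho^2\lesssim\sigma$ and $T\approx|\log\sigma|$. We must show that $|E^\flat|\lesssim\rho^2d^{\kappa-2}$. All the estimates below may be differentiated at scale $d$.

\emph{The region $d\le\rho^{4/5}$.} Replacing $\Omega$ by the flat form of Lemma~\ref{chart} changes the phase by $O(d+\sigma T)$. The second expression in~\eqref{imre} has size $\approx d^2$. The first is
\[
(\beta-\Psi_{r\tau}^2)\sinh2\tau+O(\sigma Td^2).
\]
Near a tip $\beta-\Psi_{r\tau}^2=b^2-s'^2=O(\sigma^2\ell)$, and the same bound is clear when $\ell\approx1$. Since $|\sinh2\tau|\lesssim d^2/(\sigma\ell)$, the flat phase is $O(\sigma T)$.

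The flow of $\mathfrak h_e$ and the term $v_e\cdot\psi_e$ each contribute $O(B\sigma)$. The total is $O(\rho^{4/5}+(1+B)\rho|\log\rho|)$. This is $o(1)\rho^2d^{\kappa-2}$, because $\rho^2d^{\kappa-2}\ge\rho^{3/5}$ here.

\emph{The region $d\ge\rho^{4/5}$.} Before the flow, the $i$th sheet is the graph over the special Lagrangian $\Pi_i$ with potential
\begin{equation}\label{G}
G=f_i+\sum_{e\ni i}\chi_0\zeta\,\Big(J_e+\lambda\chi\big(v_1+v_2(r-1)\big)\Big).
\end{equation}
We have $|\nabla G|+|\nabla^2G|\lesssim(1+B)\rho^2/d^2$. So the phase is $\pm\Delta_\Pi G+O((1+B)^2\rho^4/d^4)$. The error is $o(1)\rho^2d^{\kappa-2}$, because $\rho^2d^{-2-\kappa}\le\rho^{1/5}$.

The flow changes the phase by $\Delta_\Pi\mathfrak h_e+O\big((1+B)^2\sigma(\rho^2/d^2+\sigma T)\big)$, since the tangent planes are that close to those of $\Pi_i$. The terms linear in $v_e$ add up to $v_e\cdot\psi_e$. Also $\Delta_\Pi f_i=O(\sigma)$, and the derivatives of the cutoffs contribute $O(\sigma)$.

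It remains to bound $\Delta_\Pi J$. In the chart,
\[
\Delta_\Pi=\partial_r^2+\Delta_x+O(|x|+\sigma T)\nabla^2+O(1)\nabla .
\]
Replacing $|x|^2-\beta/4$ by $|x|^2$ in~\eqref{Hstar} costs $O(\rho^4/d^4)$. After this replacement there are two cases.

Where the unscaled radius is at least $3/2$, the function $J$ is $s\log|x|$ plus a function that is $O(\sigma)$ with all its derivatives. Where it is at most $2$, we have instead, up to a function of the same kind,
\[
J=b\,J_*(s/b,x),\qquad J_*(p,x)=\tfrac p2\log\big(\sqrt{p^2+|x|^2}-p\big)+\tfrac12\sqrt{p^2+|x|^2}.
\]
The function $J_*$ is harmonic in $\R^3$ off a half-line, $\partial_p^2J_*=O(1/\ell)$, and $s'/b=1+O(\ell)$. In both cases
\[
|\Delta_\Pi J|\lesssim\rho^2/d+\sigma|\log d|+\sigma T\rho^2/d^2\lesssim\rho^2d^{\kappa-2}.
\]
The constants do not depend on $B$, since $s/\lambda\to1-1/r$.
\end{proof}

\section{The linearized equation} \label{linear}

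Fix an integer $k_*$ and work on the compact piece $L^0\cap\{r\le r_{k_*+1}\}$. All estimates will be independent of $k_*$. Write $u=\log r$ and $u_k=\log r_k$. Fix a bump function $\varphi$ on $[-1,1]$ of integral $1$. Let $\psi_{i,k}$ be the transplant to the $i$th sheet of $\pm\sigma r^{-2}\varphi(u-u_k-A/2)$, with the sign of the vertex.

We impose three sets of linear conditions on a function $h$.
\begin{enumerate}
\item[(C1)] $h=0$ on the boundary.
\item[(C2)] The mean of $h$ over the part $r=r_k$ of each sheet vanishes, for $1\le k\le k_*$.
\item[(C3)] At each tip, identify a ball of radius $\approx\lambda$ with a fixed ball in $M$ by the coordinates $(\tau,\xi/b)$. On that ball $dh$ is $L^2$-orthogonal to the seven-dimensional space $d\mathcal K$.
\end{enumerate}

We record an elementary fact. Suppose that $\bar U(u)$ has bounded derivative on an interval unbounded below, and that
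\[
\bar U''+\bar U'=S+\sum_km_k\varphi(u-u_k-A/2)
\]
with $S$ and $(m_k)$ bounded. Then $\bar U'$ is the convolution of the right hand side with $e^{-u}1_{u>0}$. Integrating the equation over a block gives
\begin{equation}\label{block}
\bar U(u_{k+1})-\bar U(u_k)=\int_{u_k}^{u_{k+1}}S\,du+m_k+O(\sup|S|)+O(e^{-A/2}\sup_j|m_j|).
\end{equation}

\begin{prop}\label{inverse}
Let $A$ be large. There is a constant $C_A$ with the following property, for all small $\ep$. For every $F$ with $\|F\|_*<\infty$ there is a unique solution $(h,m,\mu)$ of
\[
\Delta h=F+\sum_{i,k}m_{i,k}\psi_{i,k}+\sum_e\mu_e\cdot\psi_e
\]
satisfying {\rm(C1)--(C3)}, and
\[
\|h\|+\max|m_{i,k}|+\max|\mu_e|\le C_A\|F\|_* .
\]
\end{prop}

\begin{proof}
There are as many multipliers as there are conditions in (C2) and (C3). So the problem has index zero, and it suffices to prove the estimate.

Suppose it fails along a sequence with $\ep\to0$, where the left hand side equals $1$ and $\|F\|_*\to0$. The functions $\psi_{i,k}$ and $\psi_e$ have bounded norm. By the Schauder estimates, either some multiplier stays away from zero, or there are points $z$ at which $d|\nabla h|/(\rho^2W)$ stays away from zero. We rescale there and show that the limit vanishes. If the boundary survives in a flat or product limit, we remove it by odd reflection.

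\emph{Step 1: the flux through a neck.} Consider a window of length $\approx\ell$ along a neck, with $T_\ell\to\infty$. Rescale lengths so that $\ell\approx1$, and divide $h$ by the value of $\rho^2(\ell/r)^\kappa$ in the window. Then
\[
|\nabla h|\lesssim w/d,\qquad w=\big((1+|\tau|)/T_\ell\big)^{1/2}.
\]
By~\eqref{thinmetric}, the average $\bar h$ of $h$ over $\phi$ satisfies
\begin{equation}\label{avg}
|\bar h_{\tau\tau}+D\bar h_{rr}|\lesssim d^\kappa+\|F\|_*\,T_\ell^{-1/2}e^{-\kappa|\tau|}.
\end{equation}
The term $d^\kappa$ includes the multipliers and the error in the metric.

Let $\varphi_0(r)$ be a bump function of width $d_0$ and height $1/d_0$, and put $I(\tau)=\int\varphi_0\bar h_\tau\,dr$. Integrating by parts once in $r$ shows that $|I'|$ is bounded by the right hand side of~\eqref{avg} plus $Cwd/d_0$. Since $|I(0)|\lesssim T_\ell^{-1/2}$, we obtain
\begin{equation}\label{flux}
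|I(\tau)|\lesssim T_\ell^{-1/2}+d^\kappa+wd/d_0\qquad\text{for }d\le d_0 .
\end{equation}

Consider a limit of type (c), (d) or (f), normalized by the value of $w$ at the base point. The first two terms of~\eqref{flux} either vanish in the limit or tend to zero at the deleted line, and so does the third. The limit therefore has no flux into the line. Its gradient is $O(1/\mathrm{dist})$. Hence \emph{the limit solves its equation across the line}. This step uses only that $\|h\|$ and $\|\Delta h\|_*$ are bounded.

\emph{Step 2: points with $d\ll\ell$.} Here $d^\kappa/w\to0$, so the limit is harmonic. In case (f) it is harmonic on $\R^3$ by Step 1, and its gradient is $O(1/|x|)$. By the mean value property it is constant.

In case (e) the $r$-derivative of the limit is harmonic and tends to zero as $|\tau|\to\infty$, uniformly in $r$. It vanishes by the maximum principle. The limit is then a harmonic function on the cylinder with coordinates $(\tau,\phi)$, with derivatives $O((1+|\tau|)^{1/2})$. So it is $c_1\tau+c_2$. To see that $c_1=0$, we show that
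\[
h^-(r,\tau)=\bar h(r,\tau)-\bar h(r,-\tau)
\]
is $o(T_\ell^{-1/2})$ at the radius $r=r_*$ of the base point, for bounded $\tau$.

At points of the window with $d\approx1$, the values of $h$ on the two sheets differ by $O(1)$. If the window is at distance $\approx r$ from the tip, this follows from (C2). Otherwise it follows by integrating $dh$ along a path through the tip on which $d\approx\ell$.

Define $\tau_1\approx T_\ell$ by $\rho e^{\tau_1}=T_\ell^{-2}$. Then $|h^-|\lesssim\log T_\ell$ at $\tau=\tau_1$. Moreover $h^-=0$ at $\tau=0$, and $|h^-|\lesssim T_\ell$ throughout. On $0\le\tau\le\tau_1$ consider
\[
C_3\frac{\log T_\ell}{\tau_1}\,\tau-C_2\rho^\kappa(e^{\kappa\tau}-1)+C_2\|F\|_*T_\ell^{-1/2}(1-e^{-\kappa\tau})+C_1T_\ell(r-r_*)^2,
\]
with constants $1\ll C_1\ll C_2\ll C_3$. This function dominates $|h^-|$ on the boundary of the region. It is a supersolution for~\eqref{avg}, because $T_\ell D\lesssim d^\kappa$ there. So it dominates $|h^-|$ everywhere, and it is $o(T_\ell^{-1/2})$ at $r=r_*$ for bounded $\tau$.

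\emph{Step 3: the remaining points, and the multipliers.} In cases (a), (b) and (c) the multiplier terms vanish in the limit.

In case (a) the limit is harmonic, with gradient $O(\hat r^{\kappa-1})$, on a rotationally symmetric plane or on its cone. It is constant by separation of variables and the choice of $\kappa$.

In case (b) it is harmonic on $M$ with growth $O(\ell^{1+\kappa}\log\ell)$. It lies in $\mathcal K$ by Lemma~\ref{liouville}, and is constant by (C3).

In case (c) it is harmonic on $\R^3$ by Step 1, with gradient $O(\ell^{1+\kappa}/d)$. So it is affine. Its gradient vanishes at the origin, so it is constant.

In case (d), and also when a multiplier stays away from zero, we take the limit on all $2N$ cones, dividing $h$ by $\sigma$. The limit is bounded, by (C2) and Step 1. If $r$ stays bounded, subtract $\sum\mu_e\cdot k_e/\lambda$, which is supported in $r\le2$. The Laplacian of what remains is radial. Its non-radial part is bounded and harmonic, hence zero. Its radial part vanishes at each $u_k$, so~\eqref{block} with $S=0$ shows that all $m_{i,k}$ vanish once $A$ is large. The radial part is then zero as well.

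Thus the limit is $0$ if $r\to\infty$, and is $\sum\mu_e\cdot k_e/\lambda$ otherwise. In the latter case the bound $|\nabla h|\lesssim\lambda\ell^{1+\kappa}/d$ shows that at each tip the two sheets of the limit have the same value and zero gradient. No non-trivial combination of the pairs~\eqref{pairs} has this property. So $\mu=0$ and the limit vanishes. This is the required contradiction.
\end{proof}

\section{Special Lagrangians associated to knots} \label{proof}

We now prove Theorem~\ref{main}.

\subsection{Solving the equation}
By Lemma~\ref{geom}, $L^0$ has an immersed Weinstein neighbourhood of radius $\approx d$, with uniform bounds at that scale. The phase of the graph of $dh$ is $E+\Delta h+\mathcal Q(h)$. Here $\mathcal Q$ consists of terms that are at least quadratic in $(\nabla h/d,\nabla^2h)$, and a term bounded by $|\nabla E||\nabla h|$. By~\eqref{small} and Proposition~\ref{error},
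\[
\|\mathcal Q(h)-\mathcal Q(h')\|_*\le o(1)\|h-h'\|
\]
on bounded sets.

Proposition~\ref{inverse} and the contraction principle now give a function $h$ on $L^0\cap\{r\le r_{k_*+1}\}$ satisfying (C1)--(C3), whose graph has phase
\begin{equation}\label{modco}
\sum m_{i,k}\psi_{i,k}+\sum\mu_e\cdot\psi_e .
\end{equation}
The solution depends continuously on the parameters and satisfies
\begin{equation}\label{bounds}
\|h\|+\max|m_{i,k}|+\max|\mu_e-v_e|\le C_A',
\end{equation}
with $C'_A$ independent of $B$. We take $B>C_A'$. Then each component of $\mu_e$ has the sign of the corresponding component of $v_e$ whenever the latter is $\pm B$.

\begin{lemma}\label{sign}
If $A$ is large and $\ep$ is small, then $m_{i,k}>0$ whenever $\theta_{i,k}=2$, and $m_{i,k}<0$ whenever $\theta_{i,k}=\frac12$.
\end{lemma}

\begin{proof}
Suppose not, take a sequence with $\ep\to0$, and rescale at the offending block. On the $i$th sheet consider $(G\pm h)/\sigma(r_k)$, with $G$ as in~\eqref{G}. After subtracting constants, it subconverges to a function $\mathcal U$ on the cone.

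The function $G$ has the singularity $s_e\log|x|$ along the half-line where $s_e>0$. By Step 1 above, $h$ contributes no flux. The nonlinear terms vanish in the limit. So $\Delta\mathcal U$ is the sum of the multiplier terms and of two line sources of density $2\pi\lim(s_e)_+/\sigma$.

The terms involving $v_e$ and $\mu_e$ are Laplacians of functions supported in $r\le2$. We subtract these functions from $\mathcal U$. The spherical mean $\bar U$ of the result satisfies the equation preceding~\eqref{block}, with
\[
S=\gamma\lim\sum_{e\ni i}(s_e)_+/\sigma .
\]
By Lemma~\ref{slow}, $S\approx1$ on all the blocks.

On the other hand, by (C1) and (C2), $\bar U(u_j)$ is the limiting mean of $G/\sigma$. This differs from that of $f_i/\sigma$ by $O(1)$. Comparing~\eqref{ode} with~\eqref{block}, we find for every block $j$ that
\[
m_{i,j}=(\theta_{i,j}-1)\int_{u_j}^{u_{j+1}}S\,du+O(1)+O(e^{-A/2}\sup_l|m_{i,l}|),
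\]
with constants independent of $A$ and $B$. Hence $\sup|m_{i,j}|\lesssim A$. For large $A$ the first term determines the sign when $j=k$, a contradiction.
\end{proof}

By the Poincar\'e--Miranda theorem there is a choice of the finitely many parameters for which all the multipliers in~\eqref{modco} vanish. Fix $\ep$ and let $k_*\to\infty$. A diagonal subsequence of the parameters converges, and by~\eqref{bounds} so does a subsequence of the functions $h$. We obtain a function $h$ on the whole of some $L^0$, with $\|h\|\le C_A'$. Its graph $L$ is an exact, properly immersed special Lagrangian.

Topologically, $L$ consists of $2N$ open balls joined in a cycle by $2N$ one-handles, with coordinates $(\tau,\xi)$. It is oriented by $\operatorname{Re}\Omega$, so it is an open solid torus. Since $\sigma T/r^2\to0$ as $r\to\infty$, its tangent cone at infinity is the union of the cones of the $\Pi_i$.

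\subsection{Embeddedness}
The graph of $dh$ is $o(1)$-close to $L^0$ in $C^1$ at scale $d$. So a self-intersection can only occur between a positive and a negative sheet, near their common ray, at a place where no neck joins them. There, after undoing the flow of $\mathfrak h_e$, they are $\pm$graphs of potentials $H^\pm$. A common point would have $H_r^++H_r^-=0$. We show that $H^\pm_r>0$ for small $\ep$. Arguing along a sequence with $\ep\to0$, we may assume that $r$ is bounded or tends to infinity.

Suppose $r$ is bounded. On the ray of an edge, in the range $\frac12\le r<r_e$, the potentials of $L^0$ satisfy $H^\pm_r\gtrsim\lambda|\tau|$. The correction from $h$ is $O(\lambda\ell^\kappa)$. This is negligible, since either $\ell\to0$ or $|\tau|\to\infty$. Elsewhere $H_r^\pm\gtrsim\Phi_0'$, and the correction is $O(\lambda r^{\kappa-1})$, which is negligible by~\eqref{Phi0}. Where $r\lesssim\ep^{1/3}$, the disjoint planes $\Pi_i$ are at distance $\gtrsim\ep^{1/3}$ from each other, which is much larger than the correction.

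Suppose $r\to\infty$, so that the ray is not that of an edge. Form the limit $\mathcal U$ as in Lemma~\ref{sign}. There are now no multipliers, and by Lemma~\ref{slow} the line sources have constant density. The difference between $\mathcal U$ and any dilate of it is therefore a bounded harmonic function on the cone, hence constant. So $r\partial_r\mathcal U$ is constant. Taking the mean shows that it equals $S>0$. Since $\Phi_0'>0$, we again have $H_r^\pm>0$.

Thus $L$ is properly embedded, and in particular complete.

\subsection{The ideal boundary}
Let $S_i=g_{\pm\pi/4}(U_{c_i})$ be the link of the cone of $\Pi_i$. It meets each sphere of the opposite sign in one \emph{marked point}. Identify a neighbourhood of $S_i$ with a neighbourhood of the zero section of the $1$-jet bundle of $S_i$. We do this so that near the marked points the graph of a function $F$ is
\[
Y=\nabla F(X),\quad a-\tfrac\pi4=\tfrac12X\cdot Y-F,\qquad\text{or}\qquad X=\nabla F(Y),\quad a-\tfrac\pi4=F-\tfrac12X\cdot Y,
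\]
for a positive or a negative vertex, respectively.

For small $n>0$, call a smooth Legendrian a \emph{chain} if it consists of the following pieces:
\begin{itemize}
\item for each edge, a Legendrian lift of the neck $\{Y=n_eX/|X|^2,\ |X|,|Y|\le\eta\}$, with $n_e\approx n$;
\item for each vertex, the graph of a function $F_i$ over $S_i$ minus two discs, with $F_i\approx n|\log n|$ and $|\nabla F_i|\lesssim n$.
\end{itemize}
Chains are embedded. A double point would lie near a marked point without a neck, and would satisfy $F_i+F_j=X\cdot Y=O(n^2)$, which is impossible.

By~\eqref{prim}, the slices of $L^0$ at large radius are chains, with $n=\sigma/P$ and $F_i=H/P$. Now consider the graphs of $\varsigma\,dh$ for $0\le\varsigma\le1$. Their slices are $C^1$-close to these chains at scale $d$. Near the marked points without necks, $F_i$ and $\nabla F_i$ change by $O(n)$. So these slices are embedded as well. It remains to show that a chain is Legendrian isotopic to $\Lambda_K$.

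Two chains with the same necks are isotopic, by linear interpolation of the $F_i$. A neck is determined by the values $F^\pm$ of the two functions on its boundary circles, through
\[
F^++F^-=n_e\big(1+\log(\eta^2/n_e)\big).
\]
We move all these values linearly to a common value. This can be done through chains, because the two values on each sphere differ by $O(n)$. So it suffices to treat one chain whose necks are all equal and symmetric, with $n_e=n$.

For a smooth closed curve $K(s)$ and a function $\varrho(s)$ with $|\varrho'|<|K'|$, put
\[
\Lambda(K,\varrho)=\{\,g_{\varrho(s)}(K(s),\nu):\ |\nu|=1,\ \nu\cdot K'(s)+\varrho'(s)=0\,\}.
\]
This is an immersed Legendrian, the envelope of the spheres with centre $K(s)$ and signed radius $\varrho(s)$. It is embedded if
\begin{equation}\label{spacelike}
|\varrho(s)-\varrho(s')|<\operatorname{dist}(K(s),K(s'))\qquad\text{for }s\ne s' .
\end{equation}
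In that case scaling $\varrho$ to zero is a Legendrian isotopy from $\Lambda(K,\varrho)$ to $\Lambda_K$.

Parametrize each edge by $s\in[0,\pi/2]$, starting from its positive vertex. Put $\varrho(\pi/4)=0$ and $\varrho'=-1+Q(s)$, where $Q$ is chosen as follows. Let $\tan s_0=n/\eta^2$. On $[s_0,\pi/2-s_0]$ take $Q=n/\sin2s$. Extend $Q$ smoothly and symmetrically, with $Q\le\eta^2$ and $-Q'\approx1/n$ on $[0,s_0]$.

In the coordinates of Lemma~\ref{chart}, $\nu\cdot K'$ is the value of $\alpha$ on $\partial_s$, namely $1-|Z|^2/2$. So the envelope condition is $|Z|^2=2Q$. Over $[s_0,\pi/2-s_0]$ this gives $X\cdot Y=Q\sin2s=n$, which is exactly our neck.

On the polygon, $s$ is the distance to the great circle containing the positive vertices. Since $\varrho$ is a function of $s$ with Lipschitz constant less than $1$, condition~\eqref{spacelike} holds with a definite margin.

Round each corner by mollifying $(K,\varrho)$ at a very small scale, in normal coordinates at the vertex. Near a positive vertex, the tangent vectors of the mollified curve lie close to the segment from $(-\mathbf t_2,\,1-Q(0))$ to $(\mathbf t_1,\,-1+Q(0))$. Every point $(\dot K,\dot\varrho)$ of that segment has $|\dot\varrho|<|\dot K|$. The same holds at a negative vertex. So~\eqref{spacelike} persists, and the knot type is unchanged.

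Finally, consider the spheres centred within $s_0$ of a positive vertex. In the direction $\nu$ such a sphere is the graph of
\[
\tfrac\pi4-\varrho(s)-K(s)\cdot\nu+O(|K(s)|^2),
\]
in normal coordinates at the vertex. This function is strictly convex in $s$. On the edges this holds because $-Q'\approx1/n$, and at the corner because $|\mathbf t_1+\mathbf t_2|<2-2\eta^2$. The envelope of these spheres is therefore the graph of the minimum over $s$. This is a smooth function $F_i$ on the complement of the two discs, with $F_i\approx n|\log n|$ and $|\nabla F_i|\lesssim s_0\lesssim n$. Negative vertices are treated in the same way.

Hence $\Lambda(K,\varrho)$ is a chain with the required necks, and the ideal boundary of $L$ is $\Lambda_K$. The circles $s=\mathrm{const}$ are meridians of $\Lambda_K$. They correspond to the waists of the necks, which bound the discs $\tau=0$ in $L$. This completes the proof of Theorem~\ref{main}. \qed

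\section{Conclusion}

The rigidity of conormal bundles found in~\cite{KM} thus places no restriction on the knot type. What changes for a knotted brane is the behaviour at infinity. The slices of our examples are all Legendrian isotopic to $\Lambda_K$, but they degenerate to a configuration of $2N$ spheres. We do not know whether a non-trivial knot can be represented by a special Lagrangian asymptotic to a multiplicity one cone with smooth link. We have also identified $L$ with the conormal bundle only through its topology, its ideal boundary and its meridian. We have not constructed a Hamiltonian isotopy between the two.

It would be interesting to know whether the grid number of $K$ determines the least volume growth of such a special Lagrangian. One can also ask whether these examples can be followed through the conifold transition, and whether the coassociative and Cayley subbundles of~\cite{KM} have a similar flexibility.

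\end{document}
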